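\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}

\begin{document}

\title{\sc Aubin-Lions-Simon Compactness on Arbitrary Moving Domains, and Global Weak Solutions for an Undamped Elastic Solid in a Viscous Fluid}
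\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Aubin-Lions-Simon compactness for incompressible velocity fields with the no-slip condition holds on every bounded open space-time set, with no regularity of the boundary or of its motion. The proof replaces conditions on the time dependence of function spaces by a uniqueness statement at a single time. We then consider a three-dimensional, nonlinearly elastic solid with inertia and \emph{without damping}, immersed in an incompressible Navier-Stokes fluid. Its displacement is unrestricted, and its energy contains a quadratic term of any order $s\in(5/2,3]$. For all finite-energy data we construct a weak solution that exists for all times, through collisions and self-contact.
\end{abstract}

\section{Introduction}

We study compactness of velocity fields defined on moving domains, and the existence problems that depend on it. The model situation is a viscous, incompressible fluid,
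\begin{equation}\label{NS}
\partial_tu+(u\cdot\nabla)u=\dv\sigma,\qquad \dv u=0\quad\text{in }F(t),\qquad \sigma=2\nu\D u-pI,
\end{equation}
where $\D u$ is the symmetric gradient. The domain $F(t)$ is either given or determined by a structure that interacts with the fluid. Approximate solutions live on different domains, and their time derivatives are controlled only against divergence-free test functions. Muha and \v Cani\'c \cite{MC19} proved a compactness theorem for this situation, assuming that the function spaces depend on time in a sufficiently regular way, and applied it to fluids interacting with thin shells. Their work leads to two questions.

The first is how much regularity of the motion is really needed. Under the no-slip condition the answer is: none (Theorem~\ref{thm:arb}). Time oscillations that escape the divergence-free test functions are potential flows, and a potential flow cannot satisfy the no-slip condition.

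The second is whether the theory of weak solutions extends from thin structures to a purely elastic \emph{bulk} solid in direct contact with the fluid. As far as we know, the existing large-data results in this setting allow only finitely many elastic modes or require viscosity in the solid, and they stop at the first collision. Our main result, Theorem~\ref{thm:main}, removes these restrictions. It gives global weak solutions in three dimensions, for arbitrary finite-energy data and large deformations.

Without damping, neither the velocity of the solid nor the highest derivatives of its deformation are known to converge strongly. We need neither. We first prove compactness of the fluid velocity, and hence of the velocity of the interface, by an argument that is insensitive to contact. We then keep the test function of the solid fixed, and transfer its mismatch at the interface to the fluid by an explicit divergence-free corrector.

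The result has two limitations. The elastic energy contains a quadratic higher-order term. Its coefficient may be arbitrarily small, but the case in which it is absent, such as the Lam\'e system, remains open. Also, no constitutive law is imposed at points of contact, and we make no claim of uniqueness.

\section{Literature review}

The classical compactness lemma is due to Aubin, Lions and Simon, see \cite{Simon}. For smoothly moving domains it goes back to Fujita and Sauer \cite{FS}. Moussa \cite{Moussa} treated a Lipschitz domain moved by $C^1$-diffeomorphisms that are continuous in time, and \cite{MC19} treats Rothe approximations on solution-dependent domains. Neustupa \cite{Neustupa} constructed weak solutions in non-smooth, continuously varying domains. Theorem~\ref{thm:abs} below is a variant, with time-dependent functionals, of the principle of Rossi and Savar\'e \cite{RS} that tightness and a weak form of convergence imply strong convergence. The role of harmonic gradients as the obstruction to compactness is known from Wolf \cite{Wolf}. Overdetermined potential flows appear in the low Mach number limit \cite{DGLM}.

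For thin structures without damping, weak solutions were obtained in \cite{Grandmont,LR}, and for unrestricted displacements in \cite{KSS}. Strong solutions for undamped shells are studied in \cite{BMSS}. In \cite{MC14} a bulk elastic layer is included, but it is separated from the fluid by a thin massive layer that moves transversally.

For bulk solids in direct contact with the fluid, strong solutions exist for a short time \cite{CS}. Weak solutions were constructed for finitely many modes in \cite{DEGT}, and with a higher-order viscosity in the solid in \cite{Boulakia}. The closest result to ours is that of Bene\v sov\'a, Kampschulte and Schwarzacher \cite{BKS}, who treat a \emph{viscoelastic} solid with a nonlinear second-gradient energy up to the first collision. Our regularizing term is of higher order than theirs, but it is conservative. It is of the kind used for undamped large-strain elastodynamics even in the absence of a fluid \cite{KR}.

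Solutions that continue through contact are known for rigid bodies \cite{SST,Feireisl}, for a beam in two dimensions \cite{CGH}, and for a viscoelastic solid in a compressible fluid \cite{KMT}. For the beam, contact was recently excluded for strong solutions \cite{Liu}. As in \cite{SST,Feireisl,CGH}, our test functions are constrained near the contact set. The skew-symmetric treatment of convection and the extension of boundary velocities along a fixed direction are adapted from \cite{CDEG}.

\section{The general compactness results}

\begin{theorem}\label{thm:abs}
Let $V\subset\subset H$ be separable Hilbert spaces, let $I\subset\R$ have finite measure, and let $\ell_j\in L^\infty(I;V')$, $j\in\mathbb N$. Assume:
\begin{itemize}
\item[(A)] $(u_n)$ is bounded in $L^\infty(I;H)$ and converges weakly to $u$ in $L^2(I;V)$.
\item[(B)] For each $j$, the functions $t\mapsto\langle\ell_j(t),u_n(t)\rangle$ are relatively compact in $L^1(I)$.
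\item[(C)] For a.e.\ $t$, the only $w\in V$ with $\langle\ell_j(t),w\rangle=0$ for all $j$ is $w=0$.
\end{itemize}
Then $u_n\to u$ in $L^2(I;H)$.
\end{theorem}

\begin{remark}
Condition (B) follows from a bound on the total variation, so it covers Rothe approximations. Condition (C) involves one time only. If $w\in L^\infty(I;V)$ violates it, then $u_n=\sin(nt)w(t)$ is a counterexample. We will use functionals $w\mapsto\mathbf 1_J(t)\int w\cdot\ph$, where $J$ is a rational interval and $\ph$ ranges over a subset of $L^2$ depending on $J$. By separability, such a family can be made countable without changing its common kernel.
\end{remark}

\begin{proof}
Put $w_n=u_n-u$. By (A) and (B), $\langle\ell_j,w_n\rangle\to0$ in $L^1(I)$. Every subsequence therefore has a further subsequence along which, for a.e.\ $t$, we have $\langle\ell_j(t),w_n(t)\rangle\to0$ for all $j$. Fix $M$, and let $f_n(t)=\|w_n(t)\|_H^2$ if $\|w_n(t)\|_V\le M$, and $f_n(t)=0$ otherwise. For a.e.\ $t$, every weak cluster point of $w_n(t)$ in $V$ is zero by (C). Since the embedding is compact, $f_n(t)\to0$. Bounded convergence and Chebyshev's inequality give
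\[
\limsup_n\int_I\|w_n\|_H^2\le C\sup_n|\{t:\|w_n(t)\|_V>M\}|\le CM^{-2}.
\]
Let $M\to\infty$.
\end{proof}

We write $A_t$ for the time slice of a set $A\subset\R\times\R^d$, $d\ge2$. A cylinder $J\times B$ is the product of an interval and a ball. In the next theorem $U$ is the region occupied by the fluid.

\begin{theorem}[Compactness on arbitrary moving domains]\label{thm:arb}
Let $U\subset O$ be open subsets of $\R\times\R^d$, and let $\Sigma=O\setminus U$. Let $u_n$ be vector fields on $O$ such that:
\begin{itemize}
\item[(A)] On each cylinder $J\times B\subset\subset O$, the sequence is bounded in $L^\infty(J;L^2(B))\cap L^2(J;H^1(B))$ and converges weakly to $u$.
\item[(B1)] On each cylinder $J\times B\subset\subset U$, $\dv u_n=0$ for large $n$, and for every divergence-free $\ph\in C_c^\infty(B)$ the functions $t\mapsto\int u_n\cdot\ph$ are relatively compact in $L^1(J)$.
\item[(B2)] $u_n\to u$ in $L^1(\Sigma\cap K)$ for each compact $K\subset O$.
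\end{itemize}
Let $O^*$ be the set of $(t,x)\in O$ for which the component of $O_t$ containing $x$ meets $\Sigma_t$ in a set of positive measure. Then $u_n\to u$ in $L^2(O^*\cap K)$ for each compact $K\subset O$.
\end{theorem}

\begin{proof}
Let $G$ be a connected finite union of rational balls, and let $J$ be a rational interval with $J\times G\subset\subset O$. Put $I=\{t\in J:|\Sigma_t\cap G|>0\}$. The set $O^*$ is the union of the countably many sets $I\times G$, and $u_n$ is locally bounded in $L^{2+4/d}$. Hence it suffices to prove convergence in $L^2(I\times G)$.

We apply Theorem~\ref{thm:abs} with $V=H^1(G)$, $H=L^2(G)$ and the functionals
\[
\mathbf 1_{J'}(t)\int_Bw\cdot\ph,\qquad \mathbf 1_{J'}(t)\int_Bw\cdot\nabla\xi,\qquad\int_{\Sigma_t\cap G}w\cdot f .
\]
Here $J'\times B\subset\subset U\cap(J\times G)$ is a rational cylinder, $\ph,\xi\in C_c^\infty(B)$, $\dv\ph=0$, and $f$ ranges over a countable set of bounded functions that is dense in $L^2(G)$. Conditions (A) and (B) hold by assumption.

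To check (C), let $t\in I$ and let $w\in H^1(G)$ be in the common kernel. Then $w$ is curl-free and divergence-free in $U_t\cap G$. It vanishes a.e.\ on $G\setminus U_t$, and therefore so does $\nabla w$. Thus the curl and the divergence of $w$, which are $L^2$ functions, vanish a.e.\ in $G$. So $w$ is harmonic in the connected set $G$ and vanishes on a set of positive measure. Hence $w=0$.
\end{proof}

\begin{remark}
If $O=(0,T)\times\R^d$ and $U$ is bounded, then $O^*=O$. One may also take for $O$ the fluid region together with a neighborhood of a patch of rigid wall, across which $u_n$ is extended by zero. The fluid velocity is then compact wherever the fluid is connected to that patch, whatever happens on the rest of the boundary. The example $u_n=\sin(nt)\nabla h$, with $h$ harmonic, shows that $O^*$ cannot in general be replaced by $O$.
\end{remark}

\section{Examples}

\subsection{The Navier-Stokes equations on an arbitrary given moving domain}

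\begin{theorem}\label{thm:NS}
Let $U$ be any bounded, relatively open subset of $[0,T)\times\R^d$, and let $u_0\in L^2(\R^d)$ be divergence-free with compact support. There is a divergence-free $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$, with $u(t)\in H^1_0(U_t)$ for a.e.\ $t$, such that
\[
\iint\big(-u\cdot\partial_t\ph-u\otimes u:\nabla\ph+\nu\nabla u:\nabla\ph\big)=\int u_0\cdot\ph(0)
\]
for all divergence-free $\ph\in C_c^\infty(U)$. Moreover, $\|u(t)\|^2+2\nu\int_\tau^t\|\nabla u\|^2\le\|u(\tau)\|^2$ for a.e.\ $\tau<t$, and also for $\tau=0$ with $u(0)=u_0$.
\end{theorem}

\begin{proof}
Let $U'\subset\subset U$ be relatively open. Let $u_n$ be a Leray-Hopf solution, in a large ball, of the Navier-Stokes equations with the friction term $n(1-\mathbf 1_{U'})u_n$, satisfying the strong energy inequality. Extend it by zero. The energy inequality gives (A), and shows that $u_n\to0$ in $L^2$ outside $U'$. The equation gives (B1) in $U'$. By Theorem~\ref{thm:arb}, a subsequence converges strongly in $L^2$. The limit satisfies the equation in $U'$ and the energy inequalities. It vanishes outside $U'$, so it lies in $H^1_0(U_t)$ for a.e.\ $t$. Now let $U'$ increase to $U$ and apply Theorem~\ref{thm:arb} again.
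\end{proof}

\subsection{Fluid-structure interaction with an undamped bulk solid}

\subsubsection{Problem definition}

The container $\Omega\subset\R^3$ is a smooth bounded domain. The reference configuration $S\subset\R^3$ is a nonempty smooth bounded open set, possibly with several components, and $\Gamma=\partial S$. The deformation is $X(t):\overline S\to\overline\Omega$, and the fluid occupies $F(t)=\Omega\setminus X(t,\overline S)$. Fix $s\in(5/2,3]$ and put $\gamma=s-5/2$. The elastic energy is
\[
E(X)=\int_SW(\nabla X)+\tfrac12a(X,X).
\]
We assume the following.
\begin{itemize}
\item[(E1)] $W$ is $C^1$ on the matrices with positive determinant, and $W(M)\ge c(\det M)^{-q}$ with $c>0$ and $q>3/\gamma$.
\item[(E2)] $a$ is a bounded, symmetric, nonnegative bilinear form on $H^s(S;\R^3)$, and $a(X,X)+\|X\|_{L^2}^2\ge c\|X\|_{H^s}^2$.
\end{itemize}
No convexity of $W$ is required. Frame-indifferent examples of $a(X,X)$ are $\alpha\int_S|\nabla^3X|^2$ and, for $s<3$, the nonlocal second-gradient energy $\alpha|\nabla^2X|^2_{H^{s-2}}$, with any $\alpha>0$.

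The fluid satisfies \eqref{NS} with $\nu>0$ and $u=0$ on $\partial\Omega$. Let $n$ be the unit normal pointing out of the fluid, and let $\rho_S>0$. The kinematic and dynamic coupling conditions are
\[
u\circ X=\partial_tX\ \text{ on }\Gamma,\qquad
\rho_S\int_S\partial_t^2X\cdot\psi+E'(X)\psi=-\int_{X(t,\Gamma)}\sigma n\cdot(\psi\circ X^{-1})\quad\text{for all }\psi .
\]
The initial deformation $X_0\in H^s(S)$ is an injective map of $\overline S$ into $\Omega$ with $\det\nabla X_0>0$ on $\overline S$. The initial velocities are $X_1\in L^2(S)$ and a divergence-free $u_0\in L^2(F(0))$ tangent to $\partial\Omega$, which we extend by zero.

Let $\cF=\{(t,x):t\ge0,\ x\in F(t)\}$. The \emph{contact set} $\cC$ consists of the points $(t,x)$ with $x\in X(t,\overline S)$ such that $x\in\partial\Omega$ or $x$ has two preimages in $\overline S$. Put $\Gamma^*=\{(t,y)\in[0,\infty)\times\Gamma:(t,X(t,y))\notin\cC\}$, and
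\begin{align*}
\cL[u,X](\ph,\psi)={}&\int_0^\infty\!\!\int_{F(t)}\big(-u\cdot\partial_t\ph-u\otimes u:\nabla\ph+2\nu\D u:\D\ph\big)-\int_{F(0)}u_0\cdot\ph(0)\\
&+\int_0^\infty\Big(E'(X)\psi-\rho_S\int_S\partial_tX\cdot\partial_t\psi\Big)-\rho_S\int_SX_1\cdot\psi(0).
\end{align*}

\begin{definition}\label{def}
A pair $(u,X)$ is a \emph{global weak solution} if the following holds.
\begin{enumerate}
\item $X\in L^\infty(0,\infty;H^s(S))\cap C([0,\infty);C^1(\overline S))$, $\partial_tX\in L^\infty(0,\infty;L^2(S))$, $X(0)=X_0$ and $\inf\det\nabla X>0$. Each $X(t)$ maps $S$ injectively into $\Omega$.
\item $\dv u=0$ in $\cF$. Each point outside $\cC$ has a neighborhood $N$ with $\nabla u\in L^2(N\cap\cF)$. Moreover, $u=0$ on $\partial\Omega$ outside $\cC$, and $u\circ X=\partial_t(X|_\Gamma)$ on $\Gamma^*$.
\item For a.e.\ $t>0$,
\[
\tfrac12\int_{F(t)}|u|^2+\tfrac{\rho_S}2\int_S|\partial_tX|^2+E(X(t))+2\nu\int_0^t\!\!\int_{F}|\D u|^2\le\tfrac12\int|u_0|^2+\tfrac{\rho_S}2\int_S|X_1|^2+E(X_0).
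\]
\item $\cL[u,X](\ph,\ph\circ X+\xi)=0$ for all $\ph\in C_c^\infty([0,\infty)\times\Omega)$ and $\xi\in C_c^\infty([0,\infty)\times\overline S)$ such that
\[
\supp\dv\ph\subset\{(t,x):x\in X(t,S)\},\qquad \supp\nabla\ph\cap\cC=\emptyset,\qquad \xi|_\Gamma=0 .
\]
\end{enumerate}
\end{definition}

The set $\cC$ is empty on an initial time interval, and there the condition on $\nabla\ph$ is void. At later times the test functions are locally constant near $\cC$ but need not vanish there. Thus the forces between touching parts of the solid are internal forces that conserve momentum.

\begin{theorem}[Main Result]\label{thm:main}
Assume (E1) and (E2). For all initial data as above there exists a global weak solution.
\end{theorem}

We begin with the geometric consequences of an energy bound. The bound on the determinant is the argument of Healey and Kr\"omer \cite{HK}. Let $\cA_\Lambda$ be the set of $X\in H^s(S)$ with $\det\nabla X>0$ on $\overline S$, $X(\overline S)\subset\overline\Omega$ and $E(X)\le\Lambda$.

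\begin{lemma}\label{lem:geom}
There are $c,C,r_0>0$, depending on $\Lambda$, with the following properties.
\begin{itemize}
\item[(i)] Every $X\in\cA_\Lambda$ satisfies $\|X\|_{H^s}\le C$ and $\det\nabla X\ge c$. It has an extension to $\R^3$, bounded in $C^{1,\gamma}$, which is bi-Lipschitz with constants $c,C$ on $B_{r_0}(y)$ for each $y\in\overline S$. Moreover, $X(B_r(y))\supset B_{cr}(X(y))$ for $r\le r_0$.
\item[(ii)] Let $X$ be a uniform limit of injective maps in $\cA_\Lambda$, and let $y\in S$. Then $X(y)\in\Omega$, and $X(y)$ has no other preimage in $\overline S$.
\end{itemize}
\end{lemma}

\begin{proof}
The $H^s$ bound follows from (E2), and $H^s\subset C^{1,\gamma}$. If $\det\nabla X(y)=\delta$ is small, then $\det\nabla X\le2\delta$ on $S\cap B_{c\delta^{1/\gamma}}(y)$. So $\Lambda\ge c\delta^{3/\gamma-q}$, which bounds $\delta$ from below. The rest of (i) is the quantitative inverse function theorem.

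For (ii), let $X_k\to X$ and $B_r(y)\subset S$ with $r\le r_0$. For large $k$, the set $X_k(B_r(y))$ contains $B_{cr/2}(X(y))$. Hence $X(y)\in\Omega$. If $X(y')=X(y)$, then $X_k(y')$ lies in this ball for large $k$, so $y'\in B_r(y)$ by injectivity. Since $r$ is arbitrarily small, $y'=y$.
\end{proof}

\subsubsection{The approximate problem}

Fix a smooth function $\omega$ that is positive in $\Omega$ and zero on $\partial\Omega$. We prevent contact at the approximate level by the potential
\[
\Pi(X)=\int_\Gamma\!\int_\Gamma\Big(\frac{|y-y'|}{|X(y)-X(y')|}\Big)^5+\int_\Gamma\omega(X(y))^{-5}.
\]
Its derivative satisfies
\begin{equation}\label{Pi}
|\Pi'(X)\psi|\le5\int_\Gamma\!\int_\Gamma\Big(\frac{|y-y'|}{|X(y)-X(y')|}\Big)^5\frac{|\psi(y)-\psi(y')|}{|X(y)-X(y')|}+C\int_\Gamma\omega(X)^{-6}|\psi| .
\end{equation}
Choose smooth $X_0^\e\to X_0$ in $H^s$ with $\e\|X_0^\e\|_{H^6}^2\le1$ for small $\e$. The approximate velocity is defined on all of $\Omega$, and incompressibility and the kinematic condition are penalized. With $F(t)$ determined by $X$, set
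\begin{align*}
\cR_\e(\ph)={}&\e\int_0^\infty\!\!\int_\Omega(\nabla u:\nabla\ph-u\cdot\partial_t\ph)-\e\int_\Omega u_0\cdot\ph(0)-\frac12\int_0^\infty\!\!\int_{F(t)}(u\cdot\ph)\dv u\\
&+\frac12\int_0^\infty\!\!\int_{X(t,\Gamma)}(u\cdot\ph)\,(u-\partial_tX\circ X^{-1})\cdot n,\\
\cS_\e(\psi)={}&\e\int_0^\infty\big((\partial_tX,\psi)_{H^6(S)}+\Pi'(X)\psi\big),\\
\cP_\e(\ph,\psi)={}&\e^{-2}\int_0^\infty\Big(\int_{F(t)}\dv u\,\dv\ph+\int_\Gamma(u\circ X-\partial_tX)\cdot(\ph\circ X-\psi)\Big).
\end{align*}
The approximate problem is
\begin{equation}\label{app}
\cL[u,X](\ph,\psi)+\cR_\e(\ph)+\cS_\e(\psi)+\cP_\e(\ph,\psi)=0,\qquad X(0)=X_0^\e ,
\end{equation}
for all \emph{admissible} pairs. This means that $\ph$ has compact support in $[0,\infty)\times\Omega$, that $\ph$ and $\nabla\ph$ are continuous, that $\partial_t\ph\in L^2$, and that $\psi\in H^1(0,\infty;H^6(S))$ vanishes for large $t$. The energy and the dissipation are
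\begin{align*}
\mathcal E_\e&=\tfrac12\int_\Omega(\mathbf 1_F+\e)|u|^2+\tfrac{\rho_S}2\int_S|\partial_tX|^2+E(X)+\e\Pi(X),\\
\mathcal D_\e&=2\nu\int_F|\D u|^2+\e\int_\Omega|\nabla u|^2+\e\|\partial_tX\|_{H^6}^2+\e^{-2}\int_F|\dv u|^2+\e^{-2}\int_\Gamma|u\circ X-\partial_tX|^2 .
\end{align*}

\begin{proposition}\label{prop:app}
For small $\e$, problem \eqref{app} has a solution with $u_\e\in L^2(0,\infty;H^1_0(\Omega))$ and $X_\e\in H^1_{\rm loc}([0,\infty);H^6(S))$. Each $X_\e(t)$ embeds $\overline S$ into $\Omega$. For a.e.\ $t$,
\begin{equation}\label{energy}
\mathcal E_\e(t)+\int_0^t\mathcal D_\e\le\mathcal E_\e(0),
\end{equation}
where $\mathcal E_\e(0)$ is computed from $u_0$, $X_0^\e$ and $X_1$.
\end{proposition}

\begin{proof}
Take linearly independent $\ph_j\in C_c^\infty(\Omega)$ whose span is $C^1$-dense in $C_c^\infty(\Omega)$, and linearly independent $\psi_j\in C^\infty(\overline S)$ whose span is dense in $H^6$. We seek $u_N\in\operatorname{span}\{\ph_j\}_{j\le N}$ and $X_N\in X_0^\e+\operatorname{span}\{\psi_j\}_{j\le N}$ satisfying \eqref{app} for test functions in these spans. This is a system of ordinary differential equations. Its initial velocities are the projections of $u_0$ and $X_1$ that are orthogonal for the kinetic energy. Its mass matrix is positive definite, and its coefficients are continuous as long as $X_N$ is an orientation-preserving embedding into $\Omega$. So it has a local solution.

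We test with $(u_N,\partial_tX_N)$, omitting the index. The transport theorem and integration by parts give
\begin{align*}
\langle\partial_t(\mathbf 1_Fu),u\rangle&=\frac12\frac d{dt}\int_F|u|^2+\frac12\int_{X(t,\Gamma)}|u|^2(\partial_tX\circ X^{-1})\cdot n,\\
-\int_Fu\otimes u:\nabla u&=\frac12\int_F|u|^2\dv u-\frac12\int_{X(t,\Gamma)}|u|^2u\cdot n .
\end{align*}
The extra terms cancel the last two terms of $\cR_\e$, and \eqref{energy} follows. In particular $X_N(t)\in\cA_\Lambda$ and $\Pi(X_N)\le\Lambda/\e$ for a fixed $\Lambda$.

Suppose that two points of $\Gamma$ at distance at least $r_0$ have images at a small distance $\delta$. Integration over their $\delta$-neighborhoods gives $\Pi\ge c\delta^{-1}$. Similarly, $\Pi\ge c\delta^{-3}$ if a point of $X_N(t,\Gamma)$ is at distance $\delta$ from $\partial\Omega$. Together with Lemma~\ref{lem:geom}, this shows that every $C^1$-limit of the maps $X_N(t)$ is an embedding into $\Omega$. Hence the solution is global.

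Now let $N\to\infty$, on an arbitrary interval $(0,T)$. Along a subsequence, $u_N\rightharpoonup u$ in $L^2(H^1_0)$, $X_N\rightharpoonup X$ in $H^1(H^6)$, and $X_N\to X$ in $C([0,T];C^3)$. The weights $m_N=\mathbf 1_{F_N}+\e$ converge a.e.\ to $m=\mathbf 1_F+\e$. Testing with $(\ph_j,0)$ bounds the variation of $t\mapsto\int m_Nu_N\cdot\ph_j$. Theorem~\ref{thm:abs} with $V=L^2$ and $H=H^{-1}$ gives $m_Nu_N\to mu$ in $L^2(H^{-1})$. Hence $\iint m_N|u_N|^2\to\iint m|u|^2$, and $u_N\to u$ in $L^2$. By the trace inequality $\|f\|_{L^2(\Gamma)}^2\le C\|f\|_{L^2(S)}\|f\|_{H^1(S)}$, also $u_N\circ X_N\to u\circ X$ in $L^2((0,T)\times\Gamma)$. Every term of \eqref{app} now contains at most one factor that converges only weakly, so we can pass to the limit. Density gives all admissible pairs, and lower semicontinuity gives \eqref{energy}.
\end{proof}

From now on $\cR_\e,\cS_\e,\cP_\e$ are evaluated at $(u_\e,X_\e)$. Constants may depend on a fixed time $T$, but not on $\e$. Since $\mathcal E_\e(0)$ converges to the initial energy, $X_\e(t)\in\cA_\Lambda$ for a fixed $\Lambda$. By \eqref{energy},
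\begin{equation}\label{H6}
\sup_{t\le T}\|X_\e(t)\|_{H^6}\le C\e^{-1/2}.
\end{equation}
The trace inequality on the \emph{solid} side gives $\|u_\e\circ X_\e\|_{L^2(\Gamma)}\le C\|u_\e\|_{H^1(\Omega)}$, however thin the fluid layer is. The right-hand side is $O(\e^{-1/2})$ in $L^2(0,T)$, while both penalized quantities are $O(\e)$ in $L^2$. Hence, for $\ph$ supported in $t\le T$,
\begin{equation}\label{R}
\Big|\cR_\e(\ph)+\e\iint u_\e\cdot\partial_t\ph\Big|\le C\sqrt\e\,\big(\|\ph\|_{L^\infty}+\|\nabla\ph\|_{L^2}\big).
\end{equation}
We will also use the standard composition estimate $\|\ph\circ X\|_{H^k}\le C_\ph(1+\|X\|_{H^k})$, for smooth $\ph$, bounded $X$ and $k\in\{s,6\}$.

\subsubsection{Compactness result}

Fix $s'\in(5/2,s)$ and put $v_\e=\mathbf 1_{F_\e}u_\e$. By \eqref{energy} and the Arzel\`a-Ascoli theorem, along a sequence $\e\to0$ and for every $T$,
\[
X_\e\to X\ \text{in }C([0,T];H^{s'}(S)),\qquad \partial_tX_\e\overset{*}{\rightharpoonup}\partial_tX,\quad v_\e\overset{*}{\rightharpoonup}v\ \text{in }L^\infty(L^2),
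\]
and $X_\e\overset{*}{\rightharpoonup}X$ in $L^\infty(H^s)$. In particular $X_\e\to X$ uniformly in time in $C^1(\overline S)$ and in $H^2(\Gamma)$.

Lemma~\ref{lem:geom} gives item 1 of Definition~\ref{def}. Two preimages of one point are at distance at least $r_0$, so $\cC$ is closed. The lemma also shows that the solid region $\{(t,x):x\in X(t,S)\}$ is open, and that each of its compact subsets lies in the approximate solid region for small $\e$. The same is true of $\cF$. The remaining set $X(t,\Gamma)$ has measure zero. Hence $v=\mathbf 1_\cF u$ for some $u$, we have $\dv u=0$ in $\cF$, and $\mathbf 1_{F_\e}\D u_\e\rightharpoonup\mathbf 1_\cF\D u$ in $L^2$. Item 3 follows from \eqref{energy} by lower semicontinuity.

\begin{proposition}\label{prop:comp}
We have $v_\e\to v$ in $L^2(0,T;H^{-1}(\Omega))$, and $u_\e\to u$ in $L^2$ on compact subsets of $\cF$.
\end{proposition}

\begin{proof}
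We apply Theorem~\ref{thm:abs} with $V=L^2(\Omega)$ and $H=H^{-1}(\Omega)$. We use the functionals $\mathbf 1_J\int_\Omega w\cdot\ph$ and $\mathbf 1_J\int_\Omega w\cdot\nabla\xi$, where $J$ is a rational interval and, for all $t\in\overline J$,
\[
\ph\in C_c^\infty(\Omega),\quad\supp\dv\ph\subset X(t,S);\qquad \xi\in C_c^\infty(\R^3),\quad\supp\xi\cap X(t,\overline S)=\emptyset .
\]
Note that $\ph$ is not restricted near the contact set.

\medskip\noindent
\textbf{Property A} follows from \eqref{energy}.

\medskip\noindent
\textbf{Property B.} For small $\e$ we have $\int v_\e\cdot\nabla\xi=-\int_{F_\e}\xi\dv u_\e$, which tends to zero in $L^2(J)$.

Next, test \eqref{app} with $(0,\zeta(t)\psi)$, where $\psi\in C_c^\infty(S)$. This bounds the derivative of $t\mapsto\int_S\partial_tX_\e\cdot\psi$ in $L^2(0,T)$. By the $L^\infty(L^2)$ bound and density,
\begin{equation}\label{solid}
\partial_tX_\e(t)\rightharpoonup\partial_tX(t)\quad\text{in }L^2(S)\text{ for a.e.\ }t.
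\end{equation}
Finally, test with $(\zeta\ph,\zeta\,\ph\circ X_\e)$, where $\zeta\in C_c^\infty(J)$. For small $\e$ the term $\cP_\e$ vanishes. The terms containing $\zeta'$ add up to $-\int\zeta'M_\e$, where
\[
M_\e(t)=\int_\Omega(v_\e+\e u_\e)\cdot\ph+\rho_S\int_S\partial_tX_\e\cdot\ph\circ X_\e .
\]
All other terms are bounded by $C\|\zeta\|_\infty$. For those in $\cL$ this follows from \eqref{energy} and the composition estimate, and for $\cR_\e$ from \eqref{R}. For $\cS_\e$ we use \eqref{H6} and \eqref{Pi}, which give
\[
\e|(\partial_tX_\e,\ph\circ X_\e)_{H^6}|\le C\sqrt\e\|\partial_tX_\e\|_{H^6},\qquad
\e|\Pi'(X_\e)(\ph\circ X_\e)|\le C\e\big(\Pi(X_\e)+1\big)\le C .
\]
Thus $M_\e$ is bounded in $BV(J)$. Its last term converges in $L^1(J)$ by \eqref{solid}, and $\e u_\e\to0$ in $L^\infty(L^2)$. Hence the functions $\int v_\e\cdot\ph$ are relatively compact in $L^1(J)$.

\medskip\noindent
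\textbf{Property C.} Fix $t$, put $K=X(t,\overline S)$, and let $w\in L^2(\Omega)$ be in the common kernel. Divergence-free $\ph$ give $w=\nabla\pi$ with $\pi\in H^1(\Omega)$. Every $f\in C_c^\infty(X(t,S))$ with mean zero is the divergence of some $\ph\in C_c^\infty(\Omega)$, so $\int\pi f=0$. After subtracting a constant, $\pi=0$ a.e.\ on $K$. Extend $\pi$ to a compactly supported function in $H^1(\R^3)$.

By Lemma~\ref{lem:geom}, $|K\cap B_r(x)|\ge cr^3$ for $x\in K$ and $r\le r_0$. Let $K_\delta$ be the $\delta$-neighborhood of $K$. Poincar\'e's inequality, on a covering of $K_\delta$ by balls centered on $K$ with bounded overlap, gives
\[
\|\pi\|_{L^2(K_\delta)}\le C\delta\|\nabla\pi\|_{L^2(K_{4\delta})}=o(\delta),
\]
because $\nabla\pi=0$ a.e.\ on $K$. Cutting off at distance $\delta$ from $K$ and mollifying, we see that $\pi$ is an $H^1$-limit of functions $\xi\in C_c^\infty(\R^3\setminus K)$. Hence $\int_\Omega|w|^2=\lim\int_\Omega w\cdot\nabla\xi=0$.

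\medskip
This proves the first assertion. On a cylinder compactly contained in $\cF$, Korn's inequality bounds $u_\e$ in $L^2(H^1)$. Ehrling's lemma then gives the second assertion.
\end{proof}

\noindent\textbf{Local coordinates at the interface.}
Let $(t_0,y_0)\in\Gamma^*$ and $x_0=X(t_0,y_0)$. Use Cartesian coordinates $(x',z)$ centered at $x_0$, with $e_z$ the normal pointing into the fluid. The point $y_0$ is the only preimage of $x_0$, and $X_\e\to X$ in $C^1$. So the inverse function theorem provides a box $Z=D\times(-r,r)\subset\subset\Omega$, with $D=\{|x'|<r\}$, and a neighborhood $J$ of $t_0$ in $[0,\infty)$, such that for $t\in\overline J$ and small $\e$
\[
Z_\e^+(t):=F_\e(t)\cap Z=\{(x',z)\in Z: z>h_\e(t,x')\},\qquad |h_\e|\le r/4,\quad|\nabla h_\e|\le1/8 .
\]
The part of $\Gamma$ that is mapped into $Z$ is parametrized by uniformly bi-Lipschitz maps $Y_\e(t):D\to\Gamma$, with
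\[
X_\e(t,Y_\e(t,x'))=(x',h_\e(t,x')).
\]
The same holds for $X$, and $h_\e,Y_\e$ converge in $C^1(D)$, uniformly in $t$. Differentiating the last identity gives
\begin{equation}\label{chart}
\|h_\e(t)\|_{H^2}+\|Y_\e(t)\|_{H^2}\le C,\qquad |\partial_th_\e|+|\partial_tY_\e|\le C|\partial_tX_\e|\circ Y_\e .
\end{equation}
After shrinking $J$, there is a neighborhood $\Gamma_0$ of $y_0$ in $\Gamma$ with $X_\e(t,\Gamma_0)\subset Z\cap\{|x'|<r/2\}$. We call $J\times\Gamma_0$ a \emph{patch}.

The sets $Z_\e^+(t)$ are star-shaped with respect to a fixed ball. Korn's inequality therefore holds on them with a uniform constant, and
\begin{equation}\label{korn}
\int_J\|u_\e\|^2_{H^1(Z_\e^+(t))}\,dt\le C .
\end{equation}
Thus the functions $u_\e(t,x',h_\e+\tau)$, on $D\times\{0<\tau<r/2\}$, are bounded in $L^\infty(L^2)\cap L^2(H^1)\subset L^{10/3}$. By Proposition~\ref{prop:comp} they converge in $L^2$ away from $\tau=0$, and hence in $L^2$ on the whole set. By the trace inequality their traces at $\tau=0$ converge in $L^2(J\times D)$. Since $u_\e\circ X_\e-\partial_tX_\e\to0$ in $L^2(\Gamma)$ in space and time, we conclude that
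\begin{equation}\label{strong}
v_\e\to v\ \text{ in }L^2_{\rm loc}\big(([0,\infty)\times\Omega)\setminus\cC\big),\qquad
\partial_tX_\e|_\Gamma\to u\circ X\ \text{ in }L^2_{\rm loc}(\Gamma^*).
\end{equation}
Near a point of $\partial\Omega$ outside $\cC$, Korn's inequality bounds $u_\e$ in $L^2(H^1)$ up to the wall, so the zero trace is preserved. This proves item 2 of Definition~\ref{def}.

\subsubsection{Passage to the limit}

Testing with $\ph\circ X_\e$ would produce terms that are quadratic in $\partial_tX_\e$ and in the highest derivatives of $X_\e$. The next lemma allows us to avoid them. For $g$ defined on $[0,\infty)\times\Gamma$, put
\[
[g]=\sup_t\big(\|g\|_{C^1(\Gamma)}+\|g\|_{H^2(\Gamma)}\big)+\|\partial_tg\|_{L^2((0,\infty)\times\Gamma)} .
\]
We use the same notation for functions on $J\times D$.

\begin{lemma}[Corrector]\label{lem:corr}
Let $J\times\Gamma_0$ be a patch, and let $g\in H^1(J;C^3(\Gamma))$ have compact support in it. For small $\e$ there is an admissible pair $(\ph_g,\psi_g)$ such that $\dv\ph_g=0$, $\ph_g\circ X_\e-\psi_g=g$ on $\Gamma$, and
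\begin{equation}\label{corr}
|\cL[u_\e,X_\e](\ph_g,\psi_g)|+|\cR_\e(\ph_g)|+|\cS_\e(\psi_g)|\le C[g].
\end{equation}
The constant and the smallness of $\e$ depend on the patch, but not on $g$.
\end{lemma}

\begin{proof}
We omit the index $\e$ on $h$ and $Y$. By \eqref{chart} and \eqref{strong}, after shrinking the patch once and for all, $\partial_th$ and $\partial_tY$ are bounded in $L^2(J\times D)$. The chain rule then gives $[g\circ Y]\le C[g]$.

\emph{Step 1: removing the flux.} For $G=(G',G_z)$ compactly supported in $D$, put
\[
f_G=G_z+h\dv G'.
\]
The integral $\int_Df_G$ is the flux of $G$ through the graph of $h$. We have
\begin{equation}\label{ft}
\partial_tf_G=\big(\partial_tG_z+\partial_th\dv G'-\nabla h\cdot\partial_tG'\big)+\dv(h\,\partial_tG').
\end{equation}
The first bracket and the field $h\,\partial_tG'$ are bounded by $C[G]$ in $L^2(J\times D)$. In particular $\|\int_Df_G\|_{H^1(J)}\le C[G]$.

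Fix $b=\beta e_z$, where $\beta\in C^\infty(\overline S)$ is nonnegative, $\beta(y_0)=1$, and $\beta|_\Gamma$ is supported in $\Gamma_0$. The flux of $b\circ Y$ is $\int_D\beta\circ Y$, which is bounded below by a positive constant. Define
\[
\lambda(t)=\frac{\int_Df_{g\circ Y}}{\int_Df_{b\circ Y}},\qquad G=(g-\lambda b)\circ Y,\qquad\psi_g=-\lambda b .
\]
Then $\int_Df_G=0$ and $\|\lambda\|_{H^1(J)}+[G]\le C[g]$.

\emph{Step 2: extension.} Let $\mathcal B$ be the Bogovski\u\i\ operator of the disc $D$ \cite[Section III.3]{Galdi}. For $f$ with mean zero supported in $\{|x'|\le r/2\}$, the field $\mathcal Bf$ is supported in a fixed compact subset of $D$, satisfies $\dv\mathcal Bf=f$, and obeys $\|\mathcal Bf\|_{W^{k+1,p}}\le C\|f\|_{W^{k,p}}$ for $k\ge0$ and $1<p<\infty$. In addition, $\|\mathcal B\dv f_1\|_{L^2}\le C\|f_1\|_{L^2}$ for compactly supported fields $f_1$.

Choose $\kappa\in C_c^\infty(-r,r)$ equal to $1$ on $[-r/2,r/2]$, and set
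\[
A=\kappa(z)\big(zG'-\mathcal Bf_G\big),\qquad\ph_g=\big(\partial_zA,\,-\dv_{x'}A\big).
\]
This field is divergence-free and compactly supported in $Z$. For fixed $\e$ the pair $(\ph_g,\psi_g)$ is admissible, because $X_\e\in H^1_{\rm loc}(C^4)$. Where $\kappa=1$,
\[
\ph_g=\big(G',\,G_z+(h-z)\dv G'\big),
\]
which equals $G$ on the graph of $h$. Hence $\ph_g\circ X_\e=g-\lambda b$ on $\Gamma$, as required. The bounds on $\mathcal B$ and \eqref{ft} give
\begin{equation}\label{lift}
\|\ph_g\|_{L^\infty}+\sup_t\|\nabla\ph_g\|_{L^2}+\big\|\sup_z|\partial_tA|\big\|_{L^2(J\times D)}\le C[g].
\end{equation}

\emph{Step 3: estimates.} The field $\partial_t\ph_g$ consists of first spatial derivatives of $\partial_tA$. We integrate by parts in $Z^+_\e(t)$ and in $\Omega$, and use the trace inequality on the graph. By \eqref{korn}, \eqref{energy} and \eqref{lift},
\[
\Big|\int_J\!\int_{F_\e}u_\e\cdot\partial_t\ph_g\Big|+\e\Big|\int_J\!\int_\Omega u_\e\cdot\partial_t\ph_g\Big|\le C[g].
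\]
The convective term is at most $\sup_t\|\nabla\ph_g\|_{L^2}\int_J\|u_\e\|_{L^4(Z_\e^+)}^2\le C[g]$. The viscous term, the initial term and the rest of $\cR_\e$ are bounded by \eqref{lift} and \eqref{R}.

The solid terms of $\cL$, and the $H^6$ term of $\cS_\e$, are bounded by $C\|\lambda\|_{H^1(J)}$, since $b$ is fixed and smooth. Finally, for $t\in J$ and $y\in\Gamma_0$ we have $\omega(X_\e(t,y))\ge c$, and $|X_\e(t,y)-X_\e(t,y')|\ge c|y-y'|$ for all $y'\in\Gamma$. So $|\Pi'(X_\e)b|\le C$ by \eqref{Pi}. This proves \eqref{corr}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to prove item 4 of Definition~\ref{def}. Let $\ph$ and $\xi$ be as there, supported in $t<T$, with $\ph$ extended by zero. Choose $\delta>0$ less than half the distance from $\supp\nabla\ph$ to $\cC$. The set
\[
\mathcal K=\{(t,y)\in[0,\infty)\times\Gamma:\operatorname{dist}((t,X(t,y)),\supp\nabla\ph)\le\delta\}
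\]
is a compact subset of $\Gamma^*$. Cover it by finitely many patches, and fix a smooth partition of unity subordinate to them.

\emph{Step 1: a fixed test function for the solid.} Mollify $X$ forward in time, and then smooth it in space. This gives smooth maps $X^k$, bounded in $L^\infty(0,T;H^s)$, such that
\[
X^k\to X\ \text{in }C([0,T];H^{s'}),\qquad\partial_tX^k\to\partial_tX\ \text{in }L^2((0,T)\times S)\text{ and in }L^2(\mathcal K).
\]
The convergence on $\mathcal K$ holds because $\partial_t(X|_\Gamma)\in L^2_{\rm loc}(\Gamma^*)$ by \eqref{strong}. Put $\psi^k=\ph\circ X^k+\xi$. On $\Gamma$, define the mismatch
\[
g_{k,\e}=\psi^k-\ph\circ X_\e=\ph\circ X^k-\ph\circ X_\e .
\]
For $(t,y)\notin\mathcal K$, the function $\ph(t,\cdot)$ is constant on $B_\delta(X(t,y))$. So $g_{k,\e}$ is supported in $\mathcal K$ for large $k$ and small $\e$. By \eqref{strong} and the convergence of $X_\e$ and $X^k$ in $C^1(\Gamma)\cap H^2(\Gamma)$,
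\begin{equation}\label{gsmall}
\lim_{k\to\infty}\limsup_{\e\to0}\,[g_{k,\e}]=0 .
\end{equation}

\emph{Step 2: correction.} Split $g_{k,\e}$ by the partition of unity, apply Lemma~\ref{lem:corr} to each piece, and add the correctors to $(\ph,\psi^k)$. For small $\e$, the resulting pair is divergence-free in $F_\e(t)$ and matches exactly on $\Gamma$. So $\cP_\e$ vanishes on it, and \eqref{app} and \eqref{corr} give
\begin{equation}\label{almost}
\big|\cL[u_\e,X_\e](\ph,\psi^k)+\cR_\e(\ph)+\cS_\e(\psi^k)\big|\le C[g_{k,\e}],
\end{equation}
with $C$ independent of $k$ and $\e$.

\emph{Step 3: the limit $\e\to0$.} Fix a large $k$. By \eqref{R} and \eqref{energy}, $\cR_\e(\ph)\to0$, and the $H^6$ term of $\cS_\e(\psi^k)$ tends to zero.

We claim that the integrands in \eqref{Pi}, for $X_\e$ and $\psi^k$, are bounded uniformly in $\e$. For $|y-y'|\le r_0$ this follows from Lemma~\ref{lem:geom}. Suppose that $|y-y'|\ge r_0$ and that $|X_\e(t,y)-X_\e(t,y')|$ is below a small threshold. By compactness, $(t,X(t,y))$ is then close to $\cC$, so $(t,y)\notin\mathcal K$. Both $X^k(t,y)$ and $X^k(t,y')$ lie in $B_\delta(X(t,y))$, and therefore $\psi^k(t,y)=\psi^k(t,y')$. Likewise $\psi^k(t,y)=0$ when $X_\e(t,y)$ is close to $\partial\Omega$, since $\ph$ has compact support in $\Omega$. This proves the claim, and $\cS_\e(\psi^k)\to0$.

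In $\cL$, the convective term converges by \eqref{strong}, because $\supp\nabla\ph$ is compact and disjoint from $\cC$. The term containing $W$ converges because $\nabla X_\e\to\nabla X$ uniformly and $\det\nabla X_\e\ge c$. The initial terms converge, and the remaining terms are linear in weakly convergent quantities. Thus \eqref{almost} yields
\[
|\cL[u,X](\ph,\psi^k)|\le C\limsup_{\e\to0}[g_{k,\e}].
\]

\emph{Step 4: the limit $k\to\infty$.} Let $\psi=\ph\circ X+\xi$. Then $\psi^k\rightharpoonup\psi$ in $L^2(H^s)$, $\partial_t\psi^k\to\partial_t\psi$ in $L^2$, and $\psi^k(0)\to\psi(0)$ uniformly. By \eqref{gsmall}, $\cL[u,X](\ph,\psi)=0$.
\end{proof}

\section{Conclusions}

Under the no-slip condition, Aubin-Lions-Simon compactness for incompressible flows requires no regularity of the moving domain. The conditions on the time dependence of function spaces can be replaced by a uniqueness property at each fixed time. For a bulk elastic solid, this property survives collisions and changes in the topology of the fluid region. Combined with the corrector of Lemma~\ref{lem:corr}, it gives global weak solutions with no dissipation in the solid. The quadratic term of order $s>5/2$ is what keeps the interface $C^1$ and the stress of highest order linear. Removing it, and identifying the forces on the contact set, remain open problems.

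\end{document}
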